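\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[lem]{Remark}
\numberwithin{equation}{section}

\title{The Quantum Spectrum and the Derived Category\\ of a Flag Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

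\begin{document}
\maketitle

\begin{abstract}
We show that the derived category of any complex flag variety $G/P$ decomposes in the way prescribed by the spectrum of its small quantum cohomology. This proves the conjecture of Kuznetsov and Smirnov on Lefschetz collections and residual categories for all flag varieties. We also show that a simple singularity of the spectrum contributes the derived category of a Dynkin quiver. This settles their conjecture on coadjoint varieties, including types $E_6$, $E_7$, and $E_8$.
\end{abstract}

\section{Introduction}
The Peterson variety of a semisimple group is the closure of the centralizer of a principal nilpotent, taken either in the flag variety or, by a theorem of B\u{a}libanu \cite{bal}, in the wonderful compactification. Its strata are the spectra of the small quantum cohomology rings of the flag varieties $Y=G/P$ of the dual group \cite{kos,kim,chow}. We will be interested in what these spectra say about coherent sheaves on $Y$.

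Dubrovin \cite{dub} conjectured that a Fano variety has a full exceptional collection exactly when its big quantum cohomology is generically semisimple. For flag varieties both properties are now known, by work of Samokhin and van der Kallen \cite{svdk} and of Li, Liu, Yu, and Zhang \cite{llyz}. Kuznetsov and Smirnov \cite{ks1,ks2} conjectured a much closer relationship. If $\omega_Y^{-1}=\cO(r)$, the group $\mu_r$ acts on the spectrum at $q=1$, freely on the locus $c_1\neq0$. They predict a decomposition
\[D^b(Y)=\Big\langle\bigoplus_\xi\cR_\xi,\ \cB,\ \cB(1),\ldots,\cB(r-1)\Big\rangle.\]
Here $\cB$ is generated by one exceptional object for each free orbit, counted with multiplicity, and the \emph{residual category} $\bigoplus\cR_\xi$ has one completely orthogonal summand for each point $\xi$ at which $c_1$ vanishes. For coadjoint varieties they predict moreover that the residual category is the derived category of a Dynkin quiver.

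These conjectures have been checked using explicit collections, for instance for some Grassmannians \cite{ks1} and for the coadjoint varieties of classical type \cite{cmps,ks2} and of type $F_4$ \cite{bks}. We will prove the first for every flag variety (Theorem \ref{lefschetz}) and the second in every type (Corollary \ref{coadjoint}). Both follow from statements valid at every value of the quantum parameters (Theorems \ref{general} and \ref{ade}). The proof is uniform and does not use \cite{svdk} or \cite{llyz}. It does not produce explicit objects, and we do not claim that they are vector bundles.

The main step is to attach exceptional objects on $G/B$ to the eigenvalues of $c_1$, in such a way that mutation along \emph{any} loop in $H^2(G/B,\C)$ returns the same objects. This forces $\Hom$ spaces to vanish, and not just Euler characteristics. We first construct such objects equivariantly, in a region where the problem reduces to $\mathbb{P}^1$. This region is a tube whose convex hull is the whole space, so the construction extends by Bochner's theorem.

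The rule for mutating is Dubrovin's, and our initial objects are a form of the windows of Halpern-Leistner \cite{hl} and the stable envelopes of Maulik and Okounkov \cite{mo}. Continuation from rank one by convexity is familiar from the theory of Eisenstein series and Whittaker functions. The use of straight segments in Section \ref{generalcase} is modelled on the solitons of Cecotti and Vafa \cite{cv}.

In Section \ref{spectrum} we degenerate the quantum cohomology of $G/B$ to that of $G/P$. In Section \ref{markings} we recall some facts about mutations. In Sections \ref{equivariant} and \ref{full} we construct the objects on $G/B$, and in Section \ref{generalcase} we descend to $G/P$. In Section \ref{lef} we deduce the first conjecture, and in Section \ref{simple} we treat simple singularities.

\section{The Quantum Spectrum}
\label{spectrum}
Let $G$ be semisimple and simply connected, with maximal torus $T$, roots $\Phi$, and Weyl group $W$ of order $n$. Let $X=G/B$, and identify its Picard group with the weight lattice $\Lambda$ so that $c_1(X)=2\rho$. A point $t=\sum t_i\omega_i$ of $\h=H^2(X,\C)$ gives quantum parameters $q^d=e^{\langle t,d\rangle}$.

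A set $I$ of simple roots gives $P$, $\Phi_I$, $\rho_I$, $W_I$, and the set $W^I$ of minimal coset representatives. Let $\pi:X\to Y=G/P$ be the projection, $F$ its fiber, and $\h_Y=H^2(Y,\C)$. For $I=\{i\}$ we write $\pi_i:X\to Y_i$.

Let $QH_{t,\lambda}$ denote small quantum cohomology with equivariant parameter $\lambda\in\mathrm{Lie}(T)$, and let $QH_t=QH_{t,0}$. For $\nu\in\h_Y$ and $y\in W^I$, the Chevalley formula \cite{mih} reads
\[\nu*\sigma_y=\nu|_y\,\sigma_y+\sum_{\beta\in\Phi^+\setminus\Phi_I}\langle\nu,\beta^\vee\rangle\, q^{d}\sigma_{ys_\beta W_I},\]
where $d=0$ if $y\beta>0$, $d=\beta^\vee$ otherwise, and only terms of the correct degree are kept. We will use the following facts.
\begin{enumerate}
\item[(Q1)] The ring $QH_{t,\lambda}(X)$ is generated by $\h$, so its points are covectors $p\in\h^*$. The multivalued form $p(dt)$ is closed, by flatness of the quantum connection. The points at $(t+2\rho\log R,R\lambda)$ are the covectors $Rp$. At $\lambda=0$ the eigenvalues $u=p(2\rho)$ of $c_1$ therefore satisfy $du=p$. The same holds for $Y_i$, whose cohomology is also generated by divisors.
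\item[(Q2)] At $\lambda=0$, the spectrum over $\h/2\pi\ii\Lambda$ is open in the Peterson variety, so it is reduced and irreducible \cite{kos,kim}. By (Q1), the set $U(t)=\{u_1,\ldots,u_n\}$ of eigenvalues has $n$ elements outside a hypersurface $\Delta_0\subset\h$, and monodromy permutes them transitively. For general $t$ no three are collinear. Otherwise one of them, and so each of them, would be identically a strict convex combination of two others.
\item[(Q3)] For real $t$ the matrix of $c_1$ is nonnegative and irreducible. By the Perron--Frobenius theorem it has a simple eigenvalue whose real part exceeds all others. The corresponding character is positive on Schubert classes.
\end{enumerate}

Fix $t''$ in the real span of $\Phi_I$. Let $u_+$ and $\chi$ be the eigenvalue and character of $QH_{t''}(F)$ given by (Q3), and put
\begin{equation}\label{ray}
t=t'+t''-2\rho_I\log\e,\qquad t'\in\h_Y,\quad q'=e^{t'}.
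\end{equation}
The following is a form of the comparison theorems of Peterson, Woodward \cite{wood}, and Leung and Li \cite{ll}.

\begin{prop}\label{degeneration}
The $\C[\lambda,q',\e]$-span $\widetilde H$ of the classes $\e^{\ell(z)}\sigma_{yz}$, for $y\in W^I$ and $z\in W_I$, is a ring. Modulo $\e$, the element $\e\nu$ acts by $1\otimes(\nu*)$ on $H_T^\bullet(Y)\otimes QH_{t''}(F)$ for every $\nu\in\h$. The map $1\otimes\chi$ identifies the factor on which $2\e\rho_I=u_+$ with the ring $QH_{t',\lambda}(Y)$.
\end{prop}
\begin{proof}
For $w\in W$ and $d$ in the coroot lattice, let $k_\gamma=\langle\gamma,d\rangle+[w\gamma<0]$, where the bracket is $1$ or $0$ according as the inequality holds. Identify $q^d\sigma_w$ with the alcove $\{k_\gamma-1<\gamma<k_\gamma\}$. Its degree is $f+b$, where $f$ is the sum of the $k_\gamma$ over $\Phi_I^+$ and $b$ is their sum over $\Phi^+\setminus\Phi_I$. If $w=yz$, then $f=\ell(z)+\langle2\rho_I,d\rangle$.

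For $\beta>0$ the step $(w,d)\mapsto(ws_\beta,d+[w\beta<0]\beta^\vee)$ raises the degree, because $\ell(s_\beta)<\langle2\rho,\beta^\vee\rangle$. The Chevalley terms are the steps, or equivalently the affine reflections, that raise it by exactly one. In the new basis they carry the factor $\e^{-\Delta f}$. Those with $\beta\in\Phi_I$ have $\Delta f=1$ and give the Chevalley formula for $F$.

Suppose $\beta\notin\Phi_I$. The group $W_I$ acts on such steps by $(w,d)\mapsto(wg^{-1},gd)$ and preserves $b$. Therefore
\[\Delta b+\sum_{\gamma\in g\Phi_I^+}\Delta k_\gamma\geq1\qquad\text{for all }g\in W_I.\]
Since $\Delta k_{-\gamma}=-\Delta k_\gamma$, we get $\Delta b\geq1$. If equality holds, all the sums vanish, and comparing adjacent positive systems gives $\Delta k_\gamma=0$ for all $\gamma\in\Phi_I$. So these terms are regular at $\e=0$. The ones that survive preserve the $\Phi_I$-alcove, and they correspond under $W_I$ to the Chevalley terms for $Y$.

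The function $\chi(q^d\sigma_z)$ on $\Phi_I$-alcoves is a positive eigenfunction of the Chevalley operator of $F$. By the uniqueness in (Q3), translation by a coweight $d$ multiplies it by a positive character of $d$. This character is $e^{\langle t'',d\rangle}$, since that is its value on the coroots. It follows that $1\otimes\chi$ intertwines, modulo $\e$, the two actions of $\h_Y$.

Finally, at $\e=q'=0$ the operators $\e\h$ and $\h_Y$ generate the whole space from $1$ over the field $\C(\lambda)$. By Nakayama's lemma $\widetilde H$ is a ring after localizing at this point, so its structure constants have no pole along $\e=0$. The map $1\otimes\chi$ is a map of cyclic modules preserving $1$, so it is a homomorphism.
\end{proof}

For small $\e>0$ this factor gives the $|W^I|$ rightmost points of $U(t)$, which we call its \emph{positive part}. Along \eqref{ray} each of them has the form $u_+/\e+g(\e)$ for a bounded Puiseux series $g$. By (Q1), $p(2\rho_I)-u_+/\e=-\e g'(\e)$ tends to $0$. So the positive part, translated by $-u_+/\e$, converges to the eigenvalues of $c_1$ on $QH_{t'}(Y)$, locally uniformly in $(q',t'')$.

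For $I=\{i\}$ we take $t''=0$, so that $t=t'+t_i\alpha_i/2$ and $\e=e^{-t_i/2}$. Then all eigenvalues are $\pm2/\e+O(1)$, and the left half is the positive part for a translate of $t'$.

\section{Marked Configurations}
\label{markings}
The \emph{height} of a complex number is its imaginary part. Let $U\subset\C$ be finite, with distinct heights. A \emph{marking} of $U$ by a triangulated category $\cD$ is a generating family of exceptional objects $E_u$, each given up to shift, such that
\[\Hom^\bullet(E_u,E_{u'})=0\quad\text{whenever $u$ is lower than $u'$.}\]
We also allow $U$ to be a finite union of cosets of $2\pi\ii\Z$. In this \emph{periodic} case $\cD$ is a $\Gm$-equivariant derived category, and we require that $E_{u-2\pi\ii}$ be the twist $E_u\langle1\rangle$ by the character of weight one. We write $\cD^{\leq c}$, $\cD^{>c}$, and so on for the subcategories generated by the objects of the indicated heights.

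Markings are transported as follows. When two points pass the same height, the object of the right point is kept and the object of the left point is mutated through it. By the braid relations \cite{bon}, this defines a covering of the space of configurations of distinct points. A continuous family of markings is called \emph{flat}.

The subcategory $\cF_c$ generated by the $E_u$ with $\re u>c$ is constant as long as no point crosses the line $\re u=c$.

\begin{lem}\label{strip}
The images in $\cF_a/\cF_b$ of the objects in the strip $a<\re u<b$ form a marking. While no point enters or leaves the strip, an image can change only when its point passes the height of a point of the strip to its right.
\end{lem}
\begin{proof}
Let $u$ be no higher than $u'$. Morphisms in the quotient are a colimit of morphisms in quotients by finitely many of the generators of $\cF_b$. Let $\cA$ and $\cB$ be generated by those of them above and below $u$. Then $\cD=\langle\cA,\mathcal W,\cB\rangle$ with $\mathcal W$ equivalent to the quotient, $E_u\in\mathcal W$, and $E_{u'}\in\langle\cA,\mathcal W\rangle$. So $\Hom^\bullet(E_u,E_{u'})$ is unchanged in the quotient. Mutations through objects of $\cF_b$ do not affect the images.
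\end{proof}

\begin{rk}\label{flags}
If $U$ is finite with distinct real parts, its markings correspond bijectively to flags of admissible subcategories whose successive quotients are generated by exceptional objects. To see this, move the points vertically until the two orders agree. When $u$ passes vertically above $u'$, one term of the flag changes. In the rank two subquotient it is generated by $E_u$ on one side and by $E_{u'}$ on the other, and $(E_u,E_{u'})$ is an exceptional pair. This determines either flag from the other.
\end{rk}

As in Picard--Lefschetz theory, a marking of a finite set assigns an object to every \emph{vanishing path} from a point of $U$ to $+\infty$, by straightening the path to a horizontal ray. Disjoint paths give an exceptional collection, ordered from top to bottom.

A \emph{cluster} is the part of $U$ in a small disc. A vanishing path from the disc gives an admissible subcategory and a marking of the cluster by it, and changing the path changes these by an equivalence. Braids supported in the disc act only on this marking, and the full twist acts by the Serre functor of the subcategory or its inverse.

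\begin{lem}\label{extension}
Let $\Omega\subset\widehat\Omega$ be domains in $\C^N$ such that $\widehat\Omega$ is the envelope of holomorphy of $\Omega$, and let $\Delta\subset\widehat\Omega$ be an analytic hypersurface. Any section over $\Omega\setminus\Delta$ of a covering of $\widehat\Omega\setminus\Delta$ extends to a global section.
\end{lem}
\begin{proof}
By a theorem of Grauert and Remmert (see \cite{jp}, Section 3.4), $\widehat\Omega\setminus\Delta$ is the envelope of holomorphy of $\Omega\setminus\Delta$. The component containing the section covers a Stein manifold, so it is Stein. Holomorphic maps to Stein manifolds extend to the envelope, and the extension is a section by the identity theorem.
\end{proof}

\section{The Equivariant Case}
\label{equivariant}
Let $\Gm$ act through $\lambda_0=2\rho^\vee$, and normalize the equivariant parameter so that $\nu|_w$ is the weight of $\cO(\nu)$ at $w$. A family of markings $\mathcal E(t)$ is \emph{symmetric} if $\mathcal E(t+2\pi\ii\nu)=\mathcal E(t)\otimes\cO(\nu)$ for $\nu\in\Lambda$, and if it commutes with the diagram automorphisms of $G$. We will show

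\begin{thm}\label{equivthm}
There is a holomorphic family $V(t)$, $t\in\h$, of $n$ unordered points of $\C/2\pi\ii\Z$ whose differentials are the points of $QH_{t,\lambda_0}(X)$. Outside its discriminant it has a symmetric flat marking by $D^b_{\Gm}(X)$.

If $t=t'+t_i\alpha_i/2$, where $t'\in\h_{Y_i}$ is fixed with all $\re t'_j\ll0$ and $t_i\to+\infty$, the real parts of the points are $\pm2e^{t_i/2}+O(1)$, and the right half generates $\pi_i^*D^b_{\Gm}(Y_i)$.
\end{thm}

We first glue markings. Let $\pi:Z\to Y$ be a projection of flag varieties, possibly the identity, with $\Gm$ acting through a regular cocharacter. For a fixed point $y\in Y$, let $C_y$ be the Schubert cell with positive tangent weights, $N_y$ its normal space, and $F_y$ the fiber. Near $\pi^{-1}(C_y)$ the variety $Z$ is equivariantly $C_y\times N_y\times F_y$. Write $y'<y$ if $C_{y'}$ lies in the boundary of $C_y$.

\begin{lem}\label{gluing}
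Let $V_y$ be periodic configurations, marked by objects $A_v$ of $\cD_y=D^b_{\Gm}(F_y)$, with all heights distinct. For $v\in V_y$ of height $h$ there is a unique object $E_v$, supported over $\overline{C_y}$ and equal to $\cO_{C_y}\boxtimes A_v$ near $\pi^{-1}(C_y)$, such that
\begin{equation}\label{window}
E_v|_{F_{y'}}\in\cD_{y'}^{<h},\qquad E_v|_{F_{y'}}\otimes\det N_{y'}\in\cD_{y'}^{>h}\qquad\text{for }y'<y.
\end{equation}
These objects mark $\bigcup V_y$, and $\cD^{\leq c}=\{E\mid E|_{F_y}\in\cD_y^{\leq c}\text{ for all }y\}$.
\end{lem}
\begin{proof}
Consider a stratum $j:C\times F\to Z$ with normal space $N$ of dimension $k$. The local cohomology of $R\Hom(E,E')$ along it is filtered with associated graded
\[R\Hom_F\big(E|_F,\ E'|_F\otimes\det N\otimes\mathrm{Sym}\,N\otimes\C[C]\big)[-k].\]
The nonconstant elements of the last two factors have negative weights, so they raise heights. If $E|_F$ has heights $\leq h$ and $E'|_F\otimes\det N$ has heights $\geq h$, then only the two components of height $h$ contribute.

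By the Koszul resolution, $j_*(\cO\boxtimes A)$ restricts on $F$ to $\bigoplus\Lambda^aN^*\otimes A[a]$. Its highest component is $A$ and its lowest is $A\otimes\det N^*[k]$. So objects as in the statement are exceptional and semiorthogonal. Any two candidates for $E_v$ have a one-dimensional $\Hom$ space, detected over $C_y$, so they are isomorphic. The objects generate by induction on the strata. The same vanishing shows that an object with restrictions in the $\cD_y^{\leq c}$ has no maps to $\cD^{>c}$, which gives the last formula.

For existence, extend across one stratum at a time, starting from any extension $E$. If the highest component of $E|_F$ is a sum of shifts of $A$ and lies above $h$, then $R\Hom(E,j_*(\cO\boxtimes A))=R\Hom(E|_F,A)$. Passing to the fiber of the coevaluation map removes this component and adds only lower ones. Finitely many steps give the first condition. Dually, using $j^!=j^*\otimes\det N[-k]$, cones of evaluation maps remove the components $A$ of $E|_F\otimes\det N$ below $h$, starting from the lowest. This adds to $E|_F$ only components below $h$, so it preserves the first condition.
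\end{proof}

\begin{rk}\label{criterion}
Let the markings of the $V_y$ vary flatly, and let $v\in V_y$ pass the height of a point $v'\in V_{y'}$ to its left. The subcategories $\cD^{\leq c}$ away from the crossing do not change, so the glued marking obeys the transport rule provided that $E_v$ does not change. By \eqref{window} this is automatic unless $y'<y$.
\end{rk}

Next let $\Gm$ act on $\mathbb P^1$ with tangent weight $m>0$ at $0$, and put $\cO(k)=\cO(k\cdot\infty)$. For $|\im s|\leq\pi$ define
\[x=\frac{2e^{s/2}}m,\qquad\eta=\sqrt{1+x^2}+\log\frac{x}{1+\sqrt{1+x^2}},\qquad V^m(s)=\{m\eta,\,-m\eta-\pi\ii m\}+2\pi\ii\Z,\]
and extend by $V^m(s+2\pi\ii)=V^m(s)+\pi\ii m$. The two points have derivatives $\pm\sqrt{e^s+m^2/4}$.

\begin{lem}\label{rankone}
The family $V^m(s)$, $s\in\C$, has a flat marking. For $\re s\ll0$ it is glued from the trivial characters at $0$ and $\infty$, placed at the continuations of $m\eta$ and $-m\eta-\pi\ii m$. For $\re s\gg0$ and $|\im s-2\pi k|<\pi+1$, the coset near $2e^{(s-2\pi\ii k)/2}$ carries the twists of $\cO(k)$.
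\end{lem}
\begin{proof}
The function $\eta$ maps $\re x>0$ conformally onto $\{\re\eta>0\}\cup\{|\im\eta|<\pi/2\}$, and sends $\pm\ii$ to $\pm\pi\ii/2$ (\cite{olv}, Chapter 10). In the strip $|\im s|<\pi$, place $\cO$ at $m\eta$, and place
\[\begin{array}{lll}
\cO(-1)&\text{at }-m\eta-\pi\ii m&\text{if }\im\eta<-\pi/2,\\
\cO_\infty&\text{at }-m\eta-\pi\ii m&\text{if }|\im\eta|<\pi/2,\\
\cO(1)&\text{at }-m\eta+\pi\ii m&\text{if }\im\eta>\pi/2.
\end{array}\]
These are markings. On the two walls $m\eta$ is the right point, and the triangles $\cO(-1)\to\cO\to\cO_\infty$ and $\cO\to\cO(1)\to\cO_\infty\langle-m\rangle$ are the required mutations.

On the strip translated by $2\pi\ii k$, tensor with $\cO(k)$. Along $\im s=\pi$ the two definitions agree where $|x|>1$. Where $|x|<1$ the right point carries $\cO_\infty$, and they differ by the second triangle. The remaining claims follow by inspection.
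\end{proof}

For large $C$, the points of $QH_{t,\lambda_0}(X)$ over $\Omega_0=\{\re t_j<-C\text{ for all }j\}$ are the differentials of holomorphic functions
\begin{equation}\label{constants}
v_w=t|_w+\sum_a(a-a\log|a|)+\pi\ii\sum_{a<0}a+O(q),
\end{equation}
where $a$ runs over the weights of $T_wX$. Write $t=t'+t_i\alpha_i/2$, and for $C'\gg C$ let
\[\Omega_i=\{\re t_i>-C-1,\ \ \re t_j'<-C'\text{ for }j\neq i\}.\]
These tubes are disjoint from one another, and each meets $\Omega_0$ in a nonempty convex set.

\begin{lem}\label{normalform}
Let $y$ be a fixed point of $Y_i$ and $m$ the weight of its fiber. The two functions $v_w$ over $y$ continue to a family on $\Omega_i$ of the form
\[V_y(t)=\kappa_y(t)+V^m(s_y(t)),\]
where $\kappa_y$ and $s_y$ are holomorphic and $|s_y-t_i|<1$. Its real parts are $\re(t'|_y\pm2e^{t_i/2})+O(1)$, with a bound independent of $C'$.
\end{lem}
\begin{proof}
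Where $q_j=0$ for all $j\neq i$, the forms $p(dt)$ are $dt'|_y\pm\sqrt{q_i+m^2/4}\,dt_i$. The first term determines $y$, because a line meets the orbit $W\lambda_0$ at most twice. So for $q_i$ in a large disc and the other $q_j$ small, the pair persists as a simply connected double cover, obtained by adjoining the square root of a small perturbation $D$ of $q_i+m^2/4$.

On this cover $p(dt)$ is a closed logarithmic form with integral residues, so the exponential of its primitive is single-valued. As $q'\to0$ the primitives approach $t'|_y+V^m(t_i)$ up to a common constant. The constants in \eqref{constants} match, because $m\eta=\frac{m}{2}s+m-m\log m+O(e^s)$.

For large $q_i$ we use Proposition \ref{degeneration}. The ring $\widetilde H$ is semisimple at $\e=q'=0$, so the $dt'$-components of $p$ are holomorphic in $(\e,q')$. Integrating them from $q'=0$ shows that the primitives differ from the model by $O(q')$, uniformly in $\e$. So the difference is uniformly small on $\Omega_i$.

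Define $s_y$ by equating the difference $\phi$ of the two points with the same difference for $V^m(s)$. Away from the branch points, the derivative $2\sqrt{e^s+m^2/4}$ of the latter is bounded below and its logarithmic derivative is bounded. So there is a unique solution near $t_i$, by Rouch\'e's theorem. Near a branch point, normalize $\phi$ to vanish on $D=0$. Since $\partial\phi/\partial t_i=2\sqrt D$, the function $\phi^{2/3}$ is $D$ times a unit, and we equate these functions instead. The sum of the two points then determines $\kappa_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equivthm}]
On $\Omega_0$ apply Lemma \ref{gluing} to the identity of $X$, placing the trivial character at $v_w$. If $w'<w$ then $\re v_{w'}>\re v_w$. By Remark \ref{criterion} the marking is flat on the open set of all configurations satisfying these inequalities. It is symmetric by construction.

On $\Omega_i$ apply Lemma \ref{gluing} to $\pi_i$, using Lemmas \ref{rankone} and \ref{normalform}. The formula for $\cD^{\leq c}$ shows that the two markings agree on $\Omega_0\cap\Omega_i$. To check flatness we may perturb the $\kappa_y$ and $s_y$ independently, so that crossings occur one at a time.

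Suppose that $v\in V_y$ lies to the right of $v'\in V_{y'}$ and that $y'<y$. Since $\re(t'|_{y'}-t'|_y)\geq C'$, the number $|\re e^{t_i/2}|$ is large and $v$ is the right point of its pair. By Lemma \ref{rankone}, the right points of all the pairs then carry twists of the same bundle $\cO(k)$. Gluing these points alone on $Y_i$ gives objects $S_v$, and by uniqueness
\[E_v=\pi_i^*S_v\otimes\cO(k\omega_i).\]
The point $v'$ is the left point of its pair, so $E_v$ does not depend on it. This proves flatness. Taking $k=0$ gives the last statement of the theorem.

The tube $\Omega=\Omega_0\cup\bigcup\Omega_i$ is connected and contains rays in all the directions $-\omega_j$ and $\alpha_i$. Since $2\rho$ is a positive combination both of the $\alpha_i$ and of the $\omega_j$, its convex hull is $\h$. By Bochner's tube theorem, $\h$ is its envelope of holomorphy. The symmetric functions of the $e^{v}$ and the inverse of their product therefore extend to $\h$. This defines $V(t)$, and the marking extends by Lemma \ref{extension}. The remaining properties persist by continuation.
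\end{proof}

\section{The Full Flag Variety}
\label{full}
In this section we remove the equivariant parameter. We will show

\begin{thm}\label{fullthm}
The family $U(t)$ has a symmetric flat marking by $D^b(X)$ on $\h\setminus\Delta_0$. There is a constant $C$ such that the right half generates $\pi_i^*D^b(Y_i)$ whenever $t=t'+t_i\alpha_i/2$ satisfies
\begin{equation}\label{region}
|\im t_i|<\pi,\qquad\re e^{t_i/2}>C,\qquad\re t_j'<1\text{ for }j\neq i.
\end{equation}
\end{thm}

For $t\notin\Delta_0$ and large $R$, the points of $QH_{t,\lambda_0/R}(X)$ are holomorphic in $1/R$. By (Q1), the points of $V(t+2\rho\log R)$ have branches satisfying
\[dv_k/dR=u_k(t)+O(1/R),\qquad v_k=Ru_k(t)+O(\log R),\]
locally uniformly in $t$. A \emph{chamber} is a component of the set where the $\re u_k$ are distinct. Letting $R\to\infty$, each chamber receives a flag $\cF_1\subset\cdots\subset\cF_n=D^b_{\Gm}(X)$, where $\cF_k$ is generated by the $k$ rightmost cosets. The quotient $\cF_k/\cF_{k-1}$ is generated by the twists of an exceptional object $\overline E_k$.

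\begin{lem}\label{half}
Let $t'\in\h_{Y_i}$ be real with all $t'_j\ll0$, and let $\e>0$ be small. In the chambers near $t'-\alpha_i\log\e$ one has $\cF_{n/2}=\pi_i^*D^b_{\Gm}(Y_i)$.
\end{lem}
\begin{proof}
Follow the path $t'+c_1(Y_i)\log R'-\alpha_i\log(\e/R)$ for $1\leq R'\leq R$. At its start Theorem \ref{equivthm} applies, and the real parts are $\pm2R/\e+O(1)$. By (Q1) and Proposition \ref{degeneration}, the eigenvalues of $c_1(Y_i)$ along it are at most $MR'$ in modulus, with $M$ independent of $\e$ and $R$. So each point moves by at most $MR$, and none crosses the imaginary axis.
\end{proof}

Translation by $2\ii\rho$ rotates $U(t)$, so it is transverse to the walls between chambers. By (Q2), at a general point of a wall at most two eigenvalues lie on any vertical line. Suppose that $u_k$ lies vertically above $u_l$, and let $\mathcal Q$ be the subquotient attached to these two cosets by Lemma \ref{strip}.

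\begin{lem}\label{wall}
There are objects $E_k,E_l$ of $\mathcal Q$ such that $\Hom^\bullet(E_l,E_k\langle j\rangle)=0$ for all $j$. Their twists together generate $\mathcal Q$, and separately they generate the intermediate term of the flag on the two sides of the wall.
\end{lem}
\begin{proof}
Let $R$ be complex. The function $\phi=v_k-v_l$ maps a region along the positive $R$-axis isomorphically onto a half-strip $\{|\re\phi|<1,\ \im\phi>c\}$. On this region the other real parts are far from these two.

The object $E_k$ attached to $v_k$ is constant where $\re\phi>0$, and $E_l$ is constant where $\re\phi<0$. Both are constant along horizontal segments with $\im\phi\notin2\pi\Z$. Since the marking is single-valued, both are constant throughout. For each $j$, the point $v_k-2\pi\ii j$ eventually lies above $v_l$.
\end{proof}

\begin{lem}\label{free}
In every chamber, $\Hom^\bullet(\overline E_k,\overline E_k\langle j\rangle)=0$ for all $k$ and all $j\neq0$.
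\end{lem}
\begin{proof}
In Lemma \ref{wall}, each component of the semiorthogonal decomposition of $\mathcal Q$ is equivalent to the quotient by the other. So the property is preserved by analytic continuation of $u_k$. By symmetry and (Q2), it is enough to check it for one eigenvalue in one chamber.

By (Q3), the subcategory $\cF_1$ is the same in all chambers near the real locus. By Lemma \ref{half} it lies in the image of every $\pi_i^*$. Now
\begin{equation}\label{intersection}
\bigcap_{i\in I}\pi_i^*D^b(Y_i)=\pi^*D^b(Y)
\end{equation}
for every $I$, because $\pi^*\pi_*$ is the composition of the functors $\pi_i^*\pi_{i*}$ along a reduced word for the longest element of $W_I$. Taking $P=G$, we see that $\overline E_1$ is a twist of $\cO_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fullthm}]
By induction on $k$, the subcategory $\cF_{k-1}$ is admissible, and we lift $\overline E_k$ to its left orthogonal. By Lemma \ref{free} the lifts form an exceptional collection in $D^b(X)$. It is full because it generates all line bundles. By Remark \ref{flags} we obtain a flat marking on each chamber, and by Lemma \ref{wall} these agree across the general points of the walls. The remaining set has real codimension two, so the marking extends over it.

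For large $C$, the two halves of $U(t)$ are separated by the imaginary axis on the connected region \eqref{region}. The last statement therefore follows from Lemma \ref{half}.
\end{proof}

\section{The General Case}
\label{generalcase}
Now let $Y=G/P$ be arbitrary. Fix $t'\in\h_Y$, and choose disjoint vanishing paths from the distinct eigenvalues $u$ of $c_1$ on $QH_{t'}(Y)$. We will show

\begin{thm}\label{general}
There is a semiorthogonal decomposition $D^b(Y)=\langle\cA_u\rangle$, ordered as the paths are, together with completely orthogonal decompositions
\[\cA_u=\bigoplus_{c_1(\xi)=u}\cA_\xi\]
indexed by the points of $\Spec QH_{t'}(Y)$. Each $\cA_\xi$ is generated by an exceptional collection whose length is the length of the local ring at $\xi$.
\end{thm}

\begin{prop}\label{descent}
For small $\e$ in \eqref{ray}, the positive part generates $\pi^*D^b(Y)$.
\end{prop}
\begin{proof}
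The subcategory $\cA$ that it generates is constant as $(t',t'')$ ranges over any compact convex set. By symmetry it is stable under tensoring with $\mathrm{Pic}(Y)$.

For $i\in I$ take $t'=0$ and let $t''$ be a large multiple of $\alpha_i$. Adding $2\rho\log\e$ rescales $U(t)$ by a positive number and gives the point $t''+c_1(Y)\log\e$, which lies in \eqref{region}. So $\cA\subset\pi_i^*D^b(Y_i)$, and by \eqref{intersection} we may view $\cA$ as a nonzero admissible subcategory of $D^b(Y)$. It is stable under the Serre functor, so it is an orthogonal summand, and $D^b(Y)$ is indecomposable.
\end{proof}

It remains to prove orthogonality. Call an arc between two points of a marked configuration \emph{inert} if the square of the half twist along it fixes the marking. After a transport that makes the arc a segment between points of adjacent heights, this says that the two objects are completely orthogonal.

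An arc is \emph{direct} if it follows a straight segment, passing any points in its interior on one side or the other. When the points are colored, an arc is \emph{mixed} if its ends have different colors.

\begin{lem}\label{arcs}
\textup{(a)} Let two direct arcs differ only in the side on which they pass a point $u$. If one of the two arcs into which $u$ cuts them is inert, then both are inert or neither is.

\textup{(b)} Let a cluster have no three collinear points. If all its mixed segments are inert, then objects of different colors are completely orthogonal.
\end{lem}
\begin{proof}
In (a), the full twist along the inert arc carries one arc to the other and fixes the marking.

For (b), translate the points of one color along a general path, and regard the others as a second color. The hypothesis persists by (a), since a point that crosses a mixed segment cuts off a mixed segment. So all crossings are orthogonal and no object changes. Moving the chosen color far above and then far below the others gives the vanishing in both directions.
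\end{proof}

Orthogonality of colors is preserved by all mutations, so it implies in turn that every mixed arc in the cluster is inert.

\begin{lem}\label{interior}
Let $t_0\in\h$, and color the points of $U(t)$ for $t$ near $t_0$ by the points of $QH_{t_0}(X)$ to which they converge. In the cluster at any eigenvalue $u$, objects of different colors are completely orthogonal.
\end{lem}
\begin{proof}
Along a general line $t_0+s\nu$, the points of color $p$ are $u+p(\nu)s+o(s)$, and the numbers $p(\nu)$ are distinct. So the colors form smaller clusters, which give a semiorthogonal decomposition. As $s$ circles the origin, the cluster undergoes a full twist composed with braids inside the colors. The marking is unchanged, so each component is stable under the Serre functor. Serre duality gives the claim.
\end{proof}

This argument fails on $Y$, where divisors need not separate the points of the spectrum. We use instead that the failure occurs in codimension two. Let $N=\h_Y\times\C^I$, and identify the open set $N^\circ=\h_Y\times(\C^*)^I$ locally with $\h$ by
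\[t=t'-\sum_{i\in I}\alpha_i\log\delta_i.\]
The path \eqref{ray} converges in $N$ to $b_0=(t',0)$.

\begin{proof}[Proof of Theorem \ref{general}]
For small $\e$ the positive part consists of one cluster for each eigenvalue $u$. By Proposition \ref{descent}, the chosen paths give the subcategories $\cA_u$.

For $a\in H^\bullet(Y)$, the characteristic polynomial of $a$ on $QH_t(X)$ has coefficients that are Laurent polynomials in $\delta$. By Proposition \ref{degeneration} for $Y_i$, they have no pole along $\delta_i=0$. So the joint eigenvalues of $H^\bullet(Y)$ have limits at $b_0$, and we color $U(t)$ by these limits on a neighborhood of $b_0$. By Proposition \ref{degeneration} for $Y$, the colors of the positive part are the points $\xi$, each occurring with its length.

For $b\in N^\circ\setminus\Delta_0$ in this neighborhood, let $L(b)\in(0,\infty]$ be the least distance between the ends of a mixed direct arc that is not inert. It is well defined by symmetry. If a pair realizes the minimum at $b$, then by Lemma \ref{arcs}(a) none of the direct arcs joining this pair is inert. Every direct arc at a nearby point deforms to a direct arc at $b$. So near $b$ the function $1/L$ is either zero or the maximum of $|u_k-u_l|^{-1}$ over these pairs. Hence $1/L$ is plurisubharmonic.

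By Lemma \ref{interior}, it is locally bounded along $\Delta_0$. It is also locally bounded near a general point of $\{\delta_i=0\}$. Indeed, there the two halves are far apart, and by (Q1) distinct points of the spectrum of $Y_i$ have distinct eigenvalues. So points of $U(t)$ that approach each other have the same color.

Thus $1/L$ extends plurisubharmonically outside an analytic set of codimension two. Plurisubharmonic functions extend across such sets \cite{gr}, so $1/L$ is bounded near $b_0$. The clusters of the positive part shrink as $\e\to0$, so eventually all their mixed segments are inert. Now apply Lemma \ref{arcs}(b), and let $\cA_\xi$ be generated by the objects of color $\xi$.
\end{proof}

\section{Lefschetz Collections}
\label{lef}
Let $\omega_Y^{-1}=\cO(r)$ and $\mathrm{QS}=\Spec QH_0(Y)$. Let $\mathrm{QS}^\times$ be the open subscheme where $c_1\neq0$, and $\mathrm{QS}^\circ$ the union of the remaining components. The element $g=e^{2\pi\ii/r}$ acts on both through the grading. The following is the conjecture of \cite{ks2} for $Y$.

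\begin{thm}\label{lefschetz}
There is a semiorthogonal decomposition
\[D^b(Y)=\langle\cR,\cB,\cB(1),\ldots,\cB(r-1)\rangle\]
with the following properties.
\begin{enumerate}
\item[\textup{(i)}] The subcategory $\cB$ is $\mathrm{Aut}(Y)$-invariant, and it is generated by an exceptional collection of length $\frac1r\,\mathrm{length}(\mathrm{QS}^\times)$.
\item[\textup{(ii)}] There is a completely orthogonal decomposition $\cR=\bigoplus_{\xi\in\mathrm{QS}^\circ}\cR_\xi$, whose summands are permuted by $\mathrm{Aut}(Y)$. Each $\cR_\xi$ is generated by an exceptional collection whose length is that of the local ring at $\xi$.
\item[\textup{(iii)}] The induced polarization $E\mapsto\mathbb L_{\cB}(E(1))$, where $\mathbb L$ is left mutation, takes $\cR_{g\xi}$ to $\cR_\xi$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose a general angle $\theta$ near $\pi$, and for $0\leq j<r$ let $S_j$ be the sector between the rays of arguments $\theta-2\pi j/r$ and $\theta-2\pi(j+1)/r$. Join the eigenvalues in $S_0$ to a large circle by disjoint paths inside $S_0$, and rotate these paths to the other sectors. Join $0$ to the circle along the ray $\theta$. Continue all paths around the outside of the circle to argument $0$. Theorem \ref{general} gives
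\[D^b(Y)=\langle\cR,\cB_0,\ldots,\cB_{r-1}\rangle,\qquad\cR=\bigoplus\cR_\xi,\]
where $\cB_j$ comes from $S_j$.

Let $\nu=c_1(\cO(1))$, and move $t'$ along the segment from $0$ to $2\pi\ii\nu$. The clusters rotate through $2\pi/r$, the color $\xi$ becomes $g\xi$, and the paths for $S_{j+1}$ deform to those for $S_j$. By symmetry, $\cB_{j+1}=\cB_j(1)$.

In the same way, the path from $0$ along the ray $\theta-2\pi/r$ deforms to the path along $\theta$. So the summand of color $\xi$ that it defines is $\cR_{g\xi}(1)$. These two paths differ by moving across $S_0$, which is left mutation through $\cB=\cB_0$. This proves (iii).

Finally, choose $G$ to cover the identity component of $\mathrm{Aut}(Y)$. Then $\mathrm{Aut}(Y)$ is generated by $G$ and the diagram automorphisms preserving $I$ \cite{dem}. The connected group $G$ fixes every exceptional object. The subcategories above are constant for small $(t',t'',\e)$, so by symmetry the diagram automorphisms preserve $\cB$ and permute the $\cR_\xi$.
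\end{proof}

\section{Simple Singularities}
\label{simple}
In this section we identify the categories $\cA_\xi$ at simple singularities. We will show

\begin{thm}\label{ade}
Suppose that the local ring of $QH_{t'}(Y)$ at $\xi$ is the Milnor algebra of a singularity of type $A$, $D$, or $E$. Then $\cA_\xi$ is equivalent to the derived category of representations of a Dynkin quiver of that type.
\end{thm}

The \emph{coadjoint variety} of a simple group is the closed orbit in the projectivization of the representation whose highest weight is the highest short root. Perrin and Smirnov \cite{ps} (see also \cite{ks2}) showed that its scheme $\mathrm{QS}^\circ$ is empty in type $A_{2k}$. Otherwise it is one point, whose local ring is the Milnor algebra of the type of the diagram of short simple roots. This gives the second conjecture of \cite{ks2}.

\begin{cor}\label{coadjoint}
For a coadjoint variety, the category $\cR$ vanishes in type $A_{2k}$. In all other types it is the derived category of the Dynkin quiver formed by the short simple roots.
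\end{cor}

Suppose that the nonzero $\Hom$ spaces between distinct members of an exceptional collection are one-dimensional and form a tree. Then there is no room for nontrivial products of any order, so the collection generates the derived category of that tree.

\begin{lem}\label{polygon}
Let a marking of a regular $k$-gon be fixed by rotation through $2\pi(k+1)/k$. Then the objects attached to radial paths form a tree of type $A_k$, in their natural order. The marking extends flatly to the critical values of any deformation of $x^{k+1}$, starting from the family $x^{k+1}+sx$.
\end{lem}
\begin{proof}
Extend the objects to a helix by $E_{j+k}=\mathsf S^{-1}E_j$, where $\mathsf S$ is the Serre functor. Rotation through $2\pi/k$ shifts the helix by one step. So, up to shifts, $E_{j+k+1}\cong E_j$ and $E_{j+1}\cong\mathsf SE_j$. Thus $\Hom^\bullet(E_j,E_{j+1})$ is one-dimensional, while for $2\leq a<k$ we have $\Hom^\bullet(E_j,E_{j+a})\cong\Hom^\bullet(E_{j+k+1},E_{j+a})=0$.

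Full exceptional collections of type $A_k$, up to shifts, correspond braid-equivariantly to factorizations of a $(k+1)$-cycle into $k$ transpositions \cite{is}. The monodromy of monic polynomials therefore gives a flat marking of their critical values. By the first part, on the family $x^{k+1}+sx$ it agrees with the given marking up to an equivalence.
\end{proof}

We will deform the spectrum inside the universal centralizer of the dual group. We use the following description, which goes back to Kostant and Peterson; see \cite{tel,jin} for the geometry and \cite{chow} for Peterson's theorem. Pulled back to $N$, the universal centralizer is a complex symplectic manifold $J\to N$ with these properties.
\begin{enumerate}
\item[(J1)] Over $N^\circ$ it is $T^*N^\circ$. The form $p(dt)-d\,p(2\rho)$, which is the Liouville form of the grading, is holomorphic on $J$.
\item[(J2)] The closure $\Sigma$ of the spectrum of $X$ is the fiber over the principal nilpotent. It is a smooth Lagrangian, finite over $N$.
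\item[(J3)] One has $J=T^*\h_Y\times J_I$, where $J_I$ is the simply connected universal centralizer for the subsystem $I$. The set $\delta=0$ in $J_I$ is the union of the central sections.
\item[(J4)] Let $K$ be a component of the reduced fiber of $J$ over $b_0$. Then $\Sigma\cap K$ is the spectrum of a small quantum cohomology ring of $Y$. The classes $\sigma_y$, $y\in W^I$, are regular on $\Sigma$ and restrict to its Schubert classes.
\end{enumerate}

\begin{lem}\label{sheet}
Along \eqref{ray}, the positive part lies on a sheet $K_\e$ of the fiber of $J$ that converges smoothly to such a component $K$, and $\Sigma\cap K=\Spec QH_{t'}(Y)$.
\end{lem}
\begin{proof}
The point $\chi$ is reduced. So near it the fiber of $J_I$ over $t''$ is a section of the group scheme $J_I$, equal to a central element times an exponential. The grading acts with weights $d\geq2$ on the base of this group scheme, and with weights $1-d$ on its Lie algebra. Rescaling by $1/\e$ therefore makes the section converge to a central one.

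By (J4), the classes $\sigma_y$ embed the flat family $\Sigma\cap K_\e$ in affine space. The same is true of the flat family in Proposition \ref{degeneration}, so the two limits agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ade}]
Choose Darboux coordinates at $\xi$ in which $K$ is the zero section and $\Sigma$ is the graph of $df$. The Milnor algebra of $f$ is the local ring at $\xi$. A quasihomogeneous singularity is determined by its Milnor algebra (\cite{gls}, Chapter I), so $f$ is simple of the given type.

Let $f_\tau$, $\tau\in D$, be a miniversal unfolding. Replace the germ of $\Sigma$ at $\xi$ by the graph of $df_\tau$, and keep the other germs over $b_0$. By (J1) there is a holomorphic function $h$ near $\xi$ such that
\[u=p(2\rho)+h+f_\tau\]
is a primitive of $p(dt)$ on this graph and equals $p(2\rho)$ at $\tau=0$. Its values give a deformation of $U(t)$ over a neighborhood of $(b_0,0)$ in $N\times D$. By symmetry, the markings descend to a covering of the complement of the discriminant and of the divisors $\delta_i=0$. Theorem \ref{fullthm} gives a section over $\tau=0$. We claim that it extends near $(b,0)$ for all $b$ outside an analytic set of codimension two.

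First let $b$ be a general point of $\delta_i=0$. By (J3) for $Y_i$, locally $J$ is the product of $T^*\h_{Y_i}$ and the surface $a^2-c\e^2=1$, and $p(2\rho)-2a/\e$ is regular. The quadratic Toda Hamiltonian is a nonzero multiple of $c$ plus terms that commute with $\e$. Its flow is tangent to $\Sigma$ and transverse to $\e=0$, so $\Sigma\to N$ is \'etale over $b$. The deformed points are therefore $\pm2/\e$ plus holomorphic functions, with distinct values for each sign. So the discriminant misses a neighborhood of $(b,0)$, and the section extends.

Next let $b$ be a general point of a component $\{s=0\}$ of $\Delta_0$. At each point over $b$, the map $\Sigma\to N$ has the form $s=x^k$ in a transverse direction. Since $\Sigma$ is a smooth Lagrangian, $p(\partial_s)$ has nonzero derivative in $x$. So the corresponding points are, up to translation, the critical values of a deformation of $x^{k+1}$. For $\tau=0$ they rotate through $2\pi(k+1)/k$ as $s$ circles the origin. By Lemma \ref{interior}, local braids act separately on the objects belonging to different points over $b$. By Lemma \ref{polygon} they act trivially. This proves the claim.

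Choose a Hartogs figure whose closure avoids the exceptional set and whose envelope contains $b_0$. After shrinking $D$, the section is defined over its product with $D$. By Lemma \ref{extension} it extends to a neighborhood of $(b_0,0)$.

Now fix a small $\e$ and a general $t''$, and write $K_\e$ as the graph of $dk_\e$. The form $p(dt)$ vanishes on $K_\e$. So the points of color $\xi$ in the positive part are, up to translation, the critical values of $f_\tau-k_\e$. Since $k_\e$ is small, this family is a versal unfolding of the given singularity at some $\tau_0\in D$. By adjusting the constant term we may assume that these points form a cluster by themselves near $\tau_0$. By orthogonality, the transport from $0$ to $\tau_0$ preserves the subcategory that they generate. So the critical values of the versal unfolding have a flat marking by $\cA_\xi$.

For a simple singularity, the map from the versal base to the space of configurations is finite, and it is a covering over the configurations of distinct points \cite{loo}. So any arc between two critical values can be contracted. If the two vanishing cycles have intersection number zero, the square of the half twist comes from a loop in the base, and the two objects are orthogonal. Otherwise its cube comes from a loop, and by Lemma \ref{polygon} the $\Hom$ space is one-dimensional. A distinguished basis of vanishing cycles whose intersection diagram is the Dynkin tree therefore gives a full exceptional collection in $\cA_\xi$ forming the same tree.
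\end{proof}

\end{document}
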